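\documentclass{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\left\langle #1 \right\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\ub}{\bar u}
\newcommand{\tZ}{\widetilde Z}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}

\title[Einstein equations with an artificial boundary]{%
Decay estimates for a constraint-preserving Sommerfeld condition and
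uniform convergence for the Einstein equations with an artificial boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the vacuum Einstein equations in harmonic coordinates on a ball
of radius $R$, under a local, first order, constraint-preserving boundary
condition of Sommerfeld type. For the associated linear problem we prove
an integrated energy estimate which is global in time and loses no
derivatives. We apply it to the small asymptotically flat spacetimes of
Lindblad and Rodnianski with decay exponent larger than $1/2$. For every
$R\ge 2$ the truncated problem has a global vacuum solution, and its
distance from the true solution in the energy norm is $O(R^{-1/2})$,
uniformly for all times. This rate is optimal when the mass is positive.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

An isolated gravitating system extends to infinity, but it is usually
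computed in a bounded region with an artificial outer boundary. To justify
this procedure one has to show that the truncated problem has a solution
for all times, and that this solution approaches the true one as the
boundary recedes.

To formulate the question, let $\eta=\mathrm{diag}(-1,1,1,1)$, and describe
a Lorentzian metric $g$ by
$u^{\mu\nu}=\sqrt{-\det g}\,g^{\mu\nu}-\eta^{\mu\nu}$. Greek tensor indices
run from $0$ to $3$, Latin ones from $1$ to $3$, and repeated indices are
summed. For a symmetric $h=(h^{\mu\nu})$ we write
$$
P_h=\pa_t^2-\Delta_x-h^{\mu\nu}\pa_\mu\pa_\nu .
$$
In harmonic coordinates the vacuum equations become
\begin{align}
P_u u&=F(u)(\pa u,\pa u),\label{Red}\\
\pa_\mu u^{\mu\nu}&=0.\label{Con}
\end{align}
Here $F(u)$ is a symmetric bilinear map depending smoothly on $u$, and
(\ref{Red}) is the reduced equation
$\mathrm{Ric}_{\mu\nu}=\nabla_{(\mu}\Gamma_{\nu)}$, where $\Gamma_\nu$
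denotes the contracted Christoffel symbols.

Put $r=|x|$, $\omega=x/r$, $\Omega=(x_i\pa_j-x_j\pa_i)_{i<j}$,
$\jb{s}=\sqrt{1+s^2}$, and $s_\pm=\max\{\pm s,0\}$. The solution to be
approximated is a smooth solution $\ub$ of (\ref{Red})--(\ref{Con}) on
$[0,\infty)\times\R^3$. We assume that, with some $M\in[0,\ve]$ and
$$
q=r+M\log(1+r)-t,\qquad \ell=\log\bigl(2+(1+t+r)\jb{q}^{-1}\bigr),
$$
it satisfies
\begin{align}
|\pa^\alpha\Omega^\beta\ub|
&\le \frac{\ve\,\ell}{1+t+r}\jb{q}^{-\min\{|\alpha|,3/2\}}
&&(|\alpha|+|\beta|\le N+2),\label{A1}\\
|\pa_t^j\Omega^\beta(\pa_t+\pa_r)(r\ub)|
&\le \frac{\ve\,\ell}{1+t+r}\jb{q_+}^{-\gamma}
&&(j+|\beta|\le N,\ r\ge2).\label{A2}
\end{align}
For the optimality statement we also use
\begin{equation}\label{A3}
r\ub^{00}(0,x)\to-2M,\qquad r\ub^{0j}(0,x)\to0\qquad (r\to\infty).
\end{equation}
By Lindblad and Rodnianski \cite{LR} and Lindblad \cite{Lin}, these three
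conditions hold for the developments of small asymptotically flat data.
No symmetry or support assumption is needed (see Lemma~\ref{Back} below).

Let $B_R=\{|x|<R\}$. For a parameter $a>0$ we introduce the six boundary
operators
\begin{equation}\label{Bop}
(\cB u)^{ij}=\theta^i_\mu\theta^j_\nu
\Bigl(\pa_t+\pa_r+\frac1r\Bigr)u^{\mu\nu},
\qquad \theta^i_0=-a\omega_i,\quad \theta^i_k=\delta_{ik}.
\end{equation}
The \emph{truncated problem} consists of (\ref{Red}) in
$(0,\infty)\times B_R$ together with
\begin{align}
&(u,\pa_tu)=(\ub,\pa_t\ub)&&\mbox{at $t=0$},\label{IC}\\
&\cB u=\chi(t)\cB\ub,\qquad \pa_\mu u^{\mu\nu}=0&&\mbox{on $r=R$}.
\label{BC}
\end{align}
Here $\chi$ is a fixed smooth function with $\chi=1$ for $t\le1/2$ and
$\chi=0$ for $t\ge1$. The term $\chi\cB\ub$ only provides compatibility at
the corner $\{t=0,\,r=R\}$, and is determined by the initial data near that
corner. For $t\ge1$ the boundary condition is homogeneous.

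\begin{theorem}\label{Main}
There is $a_0\in(0,1)$ with the following property. For $0<a\le a_0$,
$\gamma>1/2$, and $N\ge8$, there are positive constants $\ve_0$, $C$, and
$c$ such that, if $(\ref{A1})$ and $(\ref{A2})$ hold with $\ve\le\ve_0$,
then for every $R\ge2$ the truncated problem has a unique solution
$u_R\in C^\infty([0,\infty)\times\overline{B_R})$. It satisfies
$(\ref{Con})$ everywhere, and hence defines a vacuum metric. Moreover:
\begin{enumerate}
\item[{\rm (i)}] For $|\alpha|+|\beta|\le N$ and $j+|\beta|\le N$,
\begin{align}
\sup_{t\ge0}\|\pa\pa^\alpha\Omega^\beta(u_R-\ub)(t)\|_{L^2(B_R)}
&\le C\ve R^{-1/2},\label{Err1}\\
\|\pa\pa_t^j\Omega^\beta(u_R-\ub)\|_{L^2((0,\infty)\times\pa B_R)}
&\le C\ve R^{-1/2},\label{Err2}
\end{align}
and $|u_R-\ub|\le C\ve R^{-1/2}\jb{r}^{-1/2}$.
\item[{\rm (ii)}] For $t\ge2R$,
$$
\|\pa u_R(t)\|_{H^N(B_R)}+\|r^{-1}u_R(t)\|_{L^2(B_R)}
\le C\ve R^{-1/2}e^{-ct/R}.
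$$
\item[{\rm (iii)}] If $(\ref{A3})$ holds and $M>0$, then
$$
\limsup_{R\to\infty}\,R^{1/2}\sup_{t\ge0}
\|\pa(u_R-\ub)(t)\|_{L^2(B_R)}>0.
$$
\end{enumerate}
\end{theorem}

Note that $\ve_0$ does not depend on $R$. Estimate (\ref{Err2}) says that
the error in the wave signal recorded on the boundary tends to zero in the
norm of the total energy flux.

The first well-posed initial-boundary value problem for the vacuum
equations is due to Friedrich and Nagy \cite{FN}. In harmonic coordinates,
Kreiss and Winicour \cite{KW} found a hierarchy of Sommerfeld conditions
which preserves the constraints, and Kreiss, Reula, Sarbach, and Winicour
\cite{KRSW1,KRSW2} proved its well-posedness by the energy method. For
other boundary conditions see Fournodavlos and Smulevici \cite{FS} and An
and Anderson \cite{AA}. These results are local in time. Recently Su
\cite{Su} obtained a global result in two space dimensions with totally
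geodesic boundary. The accuracy of artificial boundaries has been studied
through the reflection coefficients of linearized waves, in the tradition
of Bayliss and Turkel \cite{BT}; see Buchman and Sarbach \cite{BS}, Ruiz,
Rinne, and Sarbach \cite{RRS}, and \cite{KRSW2}. The surveys
\cite{ST,Win} discuss this problem and its nonlinear difficulties. To our
knowledge, neither global existence nor convergence uniform in time has
been proved for the nonlinear vacuum equations in three space dimensions
with an artificial outer boundary.

The obstacle is the following. The energy estimates of \cite{KRSW1,KRSW2}
allow growth like $e^{Ct/R}$. They cannot be turned into decay estimates
for the reduced system, because $\pa_\mu u^{\mu\nu}$ solves a wave equation
with the Dirichlet condition, and such waves do not decay. Thus the
constraints have to be used in the interior, and this must be done without
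losing derivatives.

Our remedy is the small parameter $a$. For $a=1$, the principal part of
(\ref{BC}) is the simplest condition of \cite{KW}; see
\cite[(2.13)--(2.18)]{BKW}. Hierarchies with other speeds were already
allowed in \cite{KW,KRSW1}. When $a$ is small, the constraints force
$u^{00}$ and $u^{0j}$ to vary slowly, so that they satisfy elliptic
estimates. Their low angular modes then follow a system of ordinary
differential equations, which we compute explicitly and find to be stable.
The outcome is Theorem~\ref{Lin} below. We make no claim about $a=1$ or
about large data.

\section{The Main Estimate}\label{sec2}

In this section and the next we work on $[t_0,T]\times\overline B$, where
$B=B_1$, and all the unknown functions are smooth. We use a weight
$\Theta=e^{-\lambda t}W(t,r)$ of one of two types.
\begin{enumerate}
\item[(W0)] $\lambda=0$ and $W\equiv1$.
\item[(W1)] $\lambda\ge1$, $t_0=0$, and $T\le2$. The function $W$ is
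positive, Lipschitz, independent of $r$ for $r\le1/4$, and satisfies
$0\le\pa_rW\le-\pa_tW$. In this case the unknown functions are assumed to
vanish near $t=0$.
\end{enumerate}
We put $m=r^{-1/2}+\lambda$ and $D\phi=(\pa\phi,\phi/r)$. With norms in time
taken over $[t_0,T]$, we define
\begin{gather*}
\|f\|_*=\|\Theta^{1/2}m^{-1/2}f\|_{L^2_tL^2(B)},\qquad
\|f\|_\pa=\|\Theta^{1/2}f\|_{L^2_tL^2(\pa B)},\\
\|f\|_\circ=\|\Theta^{1/2}f\|_{L^\infty_tL^2(B)}+\|mf\|_*,\\
\tn{\phi}=\|D\phi\|_\circ+\|D\phi\|_\pa,\qquad
E[\phi]=\|(\Theta^{1/2}D\phi)(t_0)\|_{L^2(B)}.
\end{gather*}
The assumption on the smooth coefficients $h$ will be
\begin{equation}\label{hcond}
|h|\le\kappa,\qquad |\pa h|+|h|\,|\pa W|/W\le\kappa m.
\end{equation}

\begin{theorem}\label{Lin}
There are positive absolute constants $a_0$, $c_0$, and $\lambda_0\ge 1$ such
that the following holds for $0<a\le a_0$. Let $\Theta$ be of type
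{\rm (W0)}, or of type {\rm (W1)} with $\lambda\ge\lambda_0$. Let
$v=(v^{\mu\nu})$ be symmetric with $\pa_\mu v^{\mu\nu}=0$ in
$[t_0,T]\times\overline B$, and suppose that $(\ref{hcond})$ holds on the
support of $v$ with $\kappa\le c_0a$. Then
\begin{equation}\label{LinEs}
\tn{v}\le C_a\bigl(E[v]+\|P_hv\|_*+\|\cB v\|_\pa\bigr),
\end{equation}
where $C_a$ depends only on $a$.
\end{theorem}

{\it Remark}.
(1) In case (W0) the constant is independent of the length of the time
interval. This is the source of the exponential decay in
Theorem~\ref{Main}.
\smallskip\\
(2) Weights of type (W1) are needed while the outgoing radiation is still
inside the ball. They are modelled on the exterior weights of \cite{LR}.
\smallskip\\
(3) The singular factor $r^{-1/2}$ in $m$ controls the focusing of
reflected waves at the center. For integrated estimates of this kind with
variable coefficients, see Metcalfe and Sogge \cite{MS} and Hidano, Wang,
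and Yokoyama \cite{HWY}. The use of a timelike multiplier pointing out of
the domain to bound all the first derivatives on the boundary comes from
\cite{KRSW1}.
\smallskip\\
(4) The scaling and the Lorentz boosts do not preserve the boundary, and we
commute the equation for the error only with translations and rotations.
This reduced set of vector fields was used for nonlinear wave equations by
Keel, Smith, and Sogge \cite{KSS} and by Katayama and Kubo \cite{KK}.
\medskip

Theorem~\ref{Lin} is proved in section~\ref{sec3}, and Theorem~\ref{Main}
in section~\ref{sec4}. In section~\ref{sec3} the constants $C$ are
independent of $a$, $\Theta$, $t_0$, and $T$. In section~\ref{sec4} they may
depend on $a$, $\gamma$, $N$, and $\chi$, but not on $R$, $T$, or $\ve$.

\section{Proof of Theorem \ref{Lin}}\label{sec3}

We begin with an estimate for scalar functions.

\begin{lemma}\label{Scalar}
There is $c_0\in(0,1]$ such that, if $0<\tau\le1$ and $(\ref{hcond})$ holds
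on the support of $\phi$ with $\kappa\le c_0\tau$, then
$$
\tn{\phi}^2\le C\Bigl\{\tau^{-1}E[\phi]^2+\|G\|_\pa^2
+\|P_h\phi\|_*\bigl(\tn{\phi}+\tau^{-1}\|m\pa_t\phi\|_*\bigr)\Bigr\},
$$
where $G=\tau^{-1}\pa_t\phi+\pa_r\phi+\phi$, and $C$ is independent of
$\tau$.
\end{lemma}

\begin{proof}
Put $\psi=r\phi$, $A=r^{-1}|\nabla_\omega\psi|$, $\delta=\tau/6$, and
$f=\delta r^{1/2}$. Then
$$
(\pa_t-\pa_r)(\pa_t+\pa_r)\psi-r^{-2}\Delta_\omega\psi=rP_0\phi.
$$
We multiply by $2(\pa_t+f\pa_r)\psi=2r\mathcal M\phi$, where
$\mathcal M=\pa_t+f\pa_r+f/r$. Up to a divergence on $\Sp$ this gives
\begin{equation}\label{Ident}
\pa_t\mathsf e-\pa_r\mathsf j+\mathsf k=2r^2(\mathcal M\phi)P_0\phi,
\end{equation}
with
\begin{align*}
\mathsf e&=\psi_t^2+\psi_r^2+A^2+2f\psi_t\psi_r,\\
\mathsf j&=2\psi_t\psi_r+f(\psi_t^2+\psi_r^2-A^2),\\
\mathsf k&=\tfrac12\delta r^{-1/2}(\psi_t^2+\psi_r^2+3A^2).
\end{align*}
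Since $\mathsf e+\mathsf j=(1+f)(\psi_t+\psi_r)^2+(1-f)A^2\ge0$, we have
$-\Theta_t\mathsf e+\Theta_r\mathsf j\ge\lambda\Theta\mathsf e$. At $r=0$ we
have $\mathsf j=0$. At $r=1$ we have $\psi_t=\tau(G-\psi_r)$, so that
$2\psi_t\psi_r\le\tau G^2-\tau\psi_r^2$ and $\psi_t^2\le2G^2+2\psi_r^2$.
Hence
\begin{equation}\label{Flux}
\mathsf j\le-\delta(\psi_t^2+\psi_r^2+A^2)+2\tau G^2\quad\mbox{at $r=1$}.
\end{equation}
This inequality holds in fact for every $\delta\in(0,\tau/6]$.

Next, $\tn{\phi}$ is equivalent to the norm obtained by replacing $D\phi$
with $r^{-1}(\psi_t,\psi_r,A)$. To see this, it suffices to estimate
$\phi/r$. In case (W0) we use Hardy's inequality
$$
\int_0^{r_0}r^{-s-2}\psi^2dr\le4\int_0^{r_0}r^{-s}\psi_r^2dr
\qquad(s=0,\ 1/2)
$$
with $r_0=1$, and $\psi|_{r=1}^2\le\int_0^1\psi_r^2dr$. In case (W1) we use
it with $r_0=1/4$. For $r\ge1/4$ we use
$(\Theta\psi^2)(t)\le2\int_0^t\Theta\psi_t^2\,dt'$, which is valid because
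$\Theta$ is nonincreasing in $t$.

Multiplying (\ref{Ident}) by $\Theta$ and integrating, we therefore get
\begin{equation}\label{Sc1}
\delta\tn{\phi}^2\le C\Bigl\{E[\phi]^2+\tau\|G\|_\pa^2
+\sup_{t\le T}\Bigl|\int_{t_0}^t\!\int_B
\Theta(\mathcal M\phi)P_0\phi\,dx\,dt'\Bigr|\Bigr\}.
\end{equation}
Write $P_0\phi=P_h\phi+h^{\mu\nu}\pa_\mu\pa_\nu\phi$. The first term
contributes at most
$C\|P_h\phi\|_*(\|m\pa_t\phi\|_*+\delta\tn{\phi})$. For the second, let
$\xi=\pa_t+f\pa_r$ and
$$
\mathsf p^\mu=2h^{\mu\nu}(\pa_\nu\phi)\mathcal M\phi
-\xi^\mu h^{\nu\nu'}(\pa_\nu\phi)(\pa_{\nu'}\phi).
$$
Since $|\pa\xi|\le Cr^{-1/2}$ and $|\pa(f/r)|\le Cr^{-3/2}$, condition
(\ref{hcond}) gives
$$
|\mathsf p|\le C\kappa|\pa\phi||D\phi|,\qquad
\bigl|2\Theta(\mathcal M\phi)h^{\mu\nu}\pa_\mu\pa_\nu\phi
-\pa_\mu(\Theta\mathsf p^\mu)\bigr|\le C\kappa\,\Theta m|D\phi|^2.
$$
So the second term contributes at most $C\kappa\tn{\phi}^2$. For small $c_0$
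it is absorbed by the left-hand side of (\ref{Sc1}).
\end{proof}

The second lemma concerns the operator governing the low angular modes.
Let $\cH_k$ be the space of spherical harmonics of degree $k$, identified
with homogeneous harmonic polynomials. For $f\in\cH_k$ we have
$\omega_if=b_if+b_i^+f$ on $\Sp$, where
$$
b_if=\frac{\pa_if}{2k+1}\in\cH_{k-1},\qquad
b_i^+f=x_if-\frac{|x|^2\pa_if}{2k+1}\in\cH_{k+1}.
$$
The $b_i$ commute with each other, and so do the $b_i^+$. Direct computation
gives $b_jb_j=0$, and $b_jb_j^+=\pi_k:=(k+1)/(2k+1)$ on $\cH_k$. Let
$\Lambda$ and $\mathsf c$ act on $\cH_k$ as multiplication by $k$ and by
$\mathsf c_k=(k+1)(2k+3)/(k+2)$, respectively. For a scalar function $\rho$
and an $\R^3$-valued function $J$ on $\Sp$, define
$$
\cA(\rho,J)=-\mathsf c\,\Bigl(b_jJ_j,\
\bigl(b_j(\omega_iJ_j+\omega_jJ_i-\omega_i\omega_j\rho)\bigr)_{i}\Bigr).
$$
We recall the expansion in scalar and vector spherical harmonics:
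$L^2(\Sp;\R\times\R^3)$ is the orthogonal sum of the $\Lambda$-invariant
spaces
$$
\mathcal V_l=\{(f_1,\ b^+f_2+bf_3+x\times\nabla f_4)\,;\,
f_1,\dots,f_4\in\cH_l\},\qquad l\ge0.
$$

\begin{lemma}\label{Modes}
Each $\mathcal V_l$ is invariant under $\cA$, and all the eigenvalues of
$\cA$ on $\mathcal V_l$ have negative real parts.
\end{lemma}

\begin{proof}
If $J\in\cH_k^3$ is divergence-free, then
$$
b_j(\omega_iJ_j+\omega_jJ_i)=\pi_kJ_i
+\frac1{2k+3}\Bigl(J_i-\frac{2}{2k+1}x_j\pa_iJ_j\Bigr).
$$
Let $f\in\cH_l$. For $J=bf$ we have $k=l-1$ and $x_j\pa_iJ_j=kJ_i$. For
$J=x\times\nabla f$ we have $k=l$ and $x_j\pa_iJ_j=-J_i$. Thus, for $l\ge1$,
\begin{align*}
\cA(0,bf)&=-\mathsf c_{l-1}\Bigl(\pi_{l-1}+\frac1{4l^2-1}\Bigr)(0,bf),\\
\cA(0,x\times\nabla f)&=-\mathsf c_l\Bigl(\pi_l+\frac1{2l+1}\Bigr)
(0,x\times\nabla f).
\end{align*}
For $l=0$ these vectors vanish. With $d_k=\mathsf c_k\pi_k>0$, the
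commutation rules give
\begin{align*}
\cA(f,0)&=(0,\ d_{l+1}b^+f+d_{l-1}bf),\\
\cA(0,b^+f)&=(-d_lf,\ -2d_{l+1}b^+f-\mathsf c_{l-1}\pi_l\,bf).
\end{align*}
Hence $\cA$ is block triangular, and its remaining eigenvalues are the roots
of $z^2+2d_{l+1}z+d_ld_{l+1}$. These have negative real parts.
\end{proof}

We now prove Theorem~\ref{Lin}. Let $a\le1$, and put
$$
\rho=v^{00},\quad J_i=a^{-1}v^{0i},\quad S_{ij}=a^{-2}v^{ij},\qquad
V=(\rho,J),\quad U=(\rho,J,S).
$$
The constraints read
\begin{equation}\label{Con2}
\pa_t\rho=-a\dv J,\qquad \pa_tJ=-a\dv S,
\end{equation}
so that $|\pa_tV|\le Ca|\pa U|$. It suffices to show $\tn{U}\le C\cR$, where
$$
\cR=a^{-1}E[U]+\|P_hU\|_*+a^{-2}\|\cB v\|_\pa.
$$

First we use the hierarchy in the boundary condition. Set
$$
Y=J-x\rho,\qquad X=S-x\otimes J-J\otimes x+(x\otimes x)\rho.
$$
The norms $\tn{U}$ and $\tn{(\rho,Y,X)}$ are equivalent. From (\ref{Bop}) and
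(\ref{Con2}) we find on $r=1$ that
\begin{equation}\label{Hier}
\begin{aligned}
(\pa_t+\pa_r+1)X&=a^{-2}\cB v-\omega\otimes Y-Y\otimes\omega,\\
(a^{-1}\pa_t+\pa_r+1)Y&=-\dv X-3Y-\omega\rho,\\
(a^{-1}\pa_t+\pa_r+1)\rho&=-\dv Y-2\rho.
\end{aligned}
\end{equation}
In the interior, $|P_h(\rho,Y,X)|\le C(|P_hU|+|\pa V|+|V|)$. Put
$$
\cI=\|\pa V\|_*+\|V\|_*+\|V\|_\pa.
$$
Lemma~\ref{Scalar} with $\tau=1$ gives $\tn{X}\le C(\cI+\cR)$. To $Y$ and
$\rho$ we apply it with $\tau=a$. By (\ref{Con2}) we have
$a^{-1}\|m\pa_t(\rho,Y)\|_*\le C\tn{U}$, and therefore
\begin{align*}
\tn{Y}^2&\le C\bigl\{\tn{X}^2+(\cI+\cR)^2+(\cI+\cR)\tn{U}\bigr\},\\
\tn{\rho}^2&\le C\bigl\{\tn{Y}^2+(\cI+\cR)^2+(\cI+\cR)\tn{U}\bigr\}.
\end{align*}
Combining the three estimates, we obtain
\begin{equation}\label{Step1}
\tn{U}\le C(\cI+\cR)
\end{equation}
with a constant independent of $a$.

In case (W1), we have $m\ge\lambda$ and $\Theta_t\le-\lambda\Theta$.
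Integrating $\pa_t(\Theta|V|^2)$ over the boundary gives
$\lambda\|V\|_\pa\le2\|\pa_tV\|_\pa$. Thus $\cI\le C\lambda^{-1}\tn{U}$, and
(\ref{Step1}) proves the theorem in this case if $\lambda_0$ is large.

From now on we consider case (W0). We integrate $V\cdot P_hV$ by parts over
$[t_0,T]\times B$. By (\ref{Con2}), the integral of $|\pa_tV|^2$ and the
terms $\int_BV\cdot\pa_tV\,dx$ at $t=t_0,T$ are bounded by $Ca\tn{U}^2$. The
terms containing $h$ are bounded by $C\kappa\tn{U}^2$, and $\kappa\le a$.
Hence
$$
\|\pa V\|_{L^2_tL^2(B)}^2\le Ca\tn{U}^2+C\tn{U}\bigl(\|V\|_\pa+\cR\bigr).
$$
Since $m\ge1$ and
$\|V\|_{L^2(B)}\le C(\|\nabla V\|_{L^2(B)}+\|V\|_{L^2(\pa B)})$, the same
bound holds for $\cI^2$. For small $a$, (\ref{Step1}) then leads to
\begin{equation}\label{Step2}
\tn{U}\le C_1\bigl(\|V\|_\pa+\cR\bigr)
\end{equation}
with an absolute constant $C_1$.

It remains to estimate $\|V\|_\pa$. For functions on $[t_0,T]\times\Sp$, we
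write $G_1\equiv G_2$ if for every polynomial $H$ we have
$\int_{\Sp}H(G_1-G_2)d\omega=e'(t)+f(t)$ with
\begin{equation}\label{Negl}
\|e\|_{L^2}\le C_H\tn{U},\quad |e(t_0)|\le C_HE[U],\quad
\|f\|_{L^2}\le C_H(a\tn{U}+\cR),
\end{equation}
where $C_H$ is independent of $a$. This relation is preserved by $\omega_i$,
$b_i$, $\Lambda$, and $\mathsf c$, because their adjoints preserve
polynomials.

Let $\phi$ be a component of $U$. Clearly $\pa_t\phi\equiv0$. For
$H\in\cH_k$, Green's formula gives
$$
\int_{\Sp}H(\pa_r-\Lambda)\phi\,d\omega=\int_BH\Delta\phi\,dx=e'+f,
$$
where $e=\int_BH(\pa_t\phi-h^{0\nu}\pa_\nu\phi)dx$ and
$$
f=\int_B\bigl\{\pa_\mu(Hh^{\mu\nu})\pa_\nu\phi-HP_h\phi\bigr\}dx
-\int_{\Sp}H\omega_jh^{j\nu}\pa_\nu\phi\,d\omega.
$$
Since $m$ is integrable on $B$, (\ref{hcond}) implies (\ref{Negl}). Thus
$\pa_r\phi\equiv\Lambda\phi$. Comparing $\phi$ with the harmonic extension of
its boundary values, we also have on $\Sp$ the identity
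$\pa_j\phi=(2\Lambda+3)b_j\phi+\omega_j(\pa_r-\Lambda)\phi$. Writing
$\hat\phi=(\Lambda+1)(\phi|_{\Sp})$, we conclude that
$$
(\pa_t+\pa_r+1)\phi\equiv\hat\phi,\qquad
(\Lambda+1)\pa_j\phi\equiv\mathsf c\,b_j\hat\phi.
$$
The first relation and (\ref{Bop}) give
$\hat S_{ij}\equiv\omega_i\hat J_j+\omega_j\hat J_i-\omega_i\omega_j\hat\rho$.
The second relation and (\ref{Con2}) then give
$$
a^{-1}\pa_t\hat V\equiv\cA\hat V.
$$

Let $\Pi$ be the orthogonal projection onto $\bigoplus_{l\le L}\mathcal V_l$,
where $L\ge 1$, and put $y=\Pi\hat V$. Then $y'=a\cA y+a(e'+f)$, with
vector-valued $e$ and $f$ satisfying (\ref{Negl}) for a constant $C_L$. So
$z=y-ae$ solves
$$
z'=a\cA z+a(a\cA e+f).
$$
By Lemma~\ref{Modes}, $\|\exp(at\cA)\Pi\|\le C_L\exp(-c_Lat)$ for $t\ge0$,
with some $c_L>0$. Duhamel's formula and Young's inequality yield
$$
\|\Pi V\|_\pa\le\|y\|_{L^2}\le C_L(a\tn{U}+\cR).
$$
The components of $(1-\Pi)V$ contain only harmonics of degree at least $L$,
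and hence $\|(1-\Pi)V\|_\pa\le L^{-1}\|\nabla_\omega V\|_\pa\le
CL^{-1}\tn{U}$. Inserting these bounds in (\ref{Step2}), we get
$$
\tn{U}\le C_1(CL^{-1}+C_La)\tn{U}+C_1(1+C_L)\cR.
$$
We first fix $L$ large, and then $a_0$ small. This proves (\ref{LinEs}).
\qquad\qed

\section{Proof of Theorem \ref{Main}}\label{sec4}

We first check that the assumptions on $\ub$ hold for the spacetimes of
\cite{LR}.

\begin{lemma}\label{Back}
Let $1/2<\gamma<\gamma_0<1$ and $N\ge8$, and let $N'$ be sufficiently large.
Let $(g_0,k_0)$ be smooth vacuum initial data on $\R^3$ with
$(g_0)_{ij}=(1+M\chi_0(r)/r)\delta_{ij}+(g_1)_{ij}$, where the smooth
function $\chi_0$ vanishes near $0$ and equals $1$ on $[3/4,\infty)$. If
$$
\ve'=M+\sum_{|\alpha|\le N'}\bigl\|\jb{r}^{1/2+\gamma_0+|\alpha|}
\nabla^\alpha(\nabla g_1,k_0)\bigr\|_{L^2}
$$
is small enough, then the global solution in harmonic coordinates constructed
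in {\rm \cite{LR}} satisfies $(\ref{A1})$--$(\ref{A3})$ with $\ve=C\ve'$.
\end{lemma}

\begin{proof}
Write the metric as $\eta+h^0+h^1$, where
$h^0_{\mu\nu}=\chi_0(r/(1+t))Mr^{-1}\delta_{\mu\nu}$. Let $\mathsf Z$ denote
the translations, the Lorentz fields, and the scaling. Let $\mathsf Z_*$
denote the same fields in the coordinates $(t,r_*\omega)$, where
$r_*=r+M\log r$ and $r\ge2$. Note that $|r_*-t-q|\le C$. For
$|\alpha|\le N'-6$ we have
\begin{align}
|\mathsf Z^\alpha h^1|&\le C\ve'(1+t+r)^{-1+C\ve'},\label{LRes}\\
|\mathsf Z_*^\alpha h^1|&\le\frac{C\ve'}{1+t+r}
\Bigl\{\frac{\ve'}{\jb{q_+}^{1-C\ve'}}\,\frac t{r_*}
\log\frac{\jb{t+r_*}}{\jb{t-r_*}}+\frac1{\jb{q}^{\gamma_0-C\ve'}}\Bigr\}.
\label{Les}
\end{align}
The first bound is from \cite[Theorem 1.1]{LR}. The second, which we use only
for $r\ge2$, is \cite[Proposition 17]{Lin} (see also
\cite[Proposition 2.1]{HL}).

Now $\ub$ is a smooth function of $h^0+h^1$. Thus $\ub=u_0+u_1$, where the
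only nonzero component of $u_0$ is $u_0^{00}=-2M\chi_0(r/(1+t))/r$, and
(\ref{Les}) gives
$$
|\mathsf Z_*^\alpha u_1|\le C\ve'(1+t+r)^{-1}\ell\jb{q_+}^{-\gamma}
\qquad(r\ge2).
$$
This proves (\ref{A3}), and $u_0$ clearly obeys (\ref{A1}) and (\ref{A2}).
For $r\ge2$ we have
$$
\jb{q}|\pa f|+|(\pa_t+\pa_r)(rf)|\le C\sum_{|\alpha|\le1}|\mathsf Z_*^\alpha f|.
$$
Hence we get (\ref{A2}), and also (\ref{A1}) for $|\alpha|\le1$ and $r\ge2$.
Iterating the bound for $\pa f$, we get (\ref{A1}) for all $\alpha$ when
$r\ge\max\{2,(1+t)/2\}$. In the complementary region, (\ref{LRes}) gives
$|\pa^\alpha\Omega^\beta\ub|\le C\ve'(1+t)^{-1-|\alpha|+C\ve'}$, which implies
(\ref{A1}) for $|\alpha|\ge2$. The remaining case $|\alpha|\le1$, $r\le2$
follows by integration in $r$ from $r=2$.
\end{proof}

Equations (\ref{Red})--(\ref{Con}) are invariant under scaling. Until the
proof of (iii), we replace $(t,x)$ by $(Rt,Rx)$ and keep the names $u$ and
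$\ub$. The domain becomes $B$, and the error $w=u-\ub$ satisfies
\begin{align}
P_uw&=w^{\mu\nu}\pa_\mu\pa_\nu\ub+F(u)(\pa w,2\pa\ub+\pa w)
+\{F(u)-F(\ub)\}(\pa\ub,\pa\ub),\label{Weq}\\
\cB w&=Q:=(\chi(Rt)-1)\cB\ub\quad\mbox{on $r=1$}.\label{Wbc}
\end{align}

\begin{lemma}\label{Local}
The truncated problem has a unique smooth local solution. It can be
continued as long as $|u|$ stays below a constant depending only on $a$ and
the $C^2$ norm of $u$ stays bounded. It satisfies $(\ref{Con})$. The error
$w$ vanishes near $t=0$ and is supported in $\cD=\{r+2t\ge1,\ r\le1\}$.
\end{lemma}

\begin{proof}
We use the standard local theory for quasilinear symmetric hyperbolic systems
with a noncharacteristic boundary and maximal, strictly dissipative linear
boundary conditions. Smooth compatible data give a unique smooth solution,
which persists as long as it is bounded in $W^{1,\infty}$ and takes values in
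a compact set on which these structural conditions hold
(see \cite{Gue} and \cite[Chapter 11]{BGS}).

Form $(\rho,Y,X)$ from $u$ as in section~\ref{sec3}. These unknowns satisfy
wave equations with principal part $P_u$, and the ten boundary conditions
take the form (\ref{Hier}). We apply the first order reduction of
\cite[sections II and III]{KRSW2} along $\xi=\pa_t+\delta x\cdot\nabla_x$,
with $\delta=a/6$. For each component $\phi$ and its gradient $\Phi$, the
reduced system consists of the wave equation and
$$
\xi\phi=\xi^\mu\Phi_\mu,\qquad \xi^\mu(\pa_\mu\Phi_\nu-\pa_\nu\Phi_\mu)=0.
$$
It is symmetric hyperbolic. It propagates $\Phi=d\phi$, because $\xi$ points
out of the domain. At $u=0$, the boundary form of one component is
$$
2\Phi_t\Phi_r+\delta(\Phi_t^2+\Phi_r^2-|\Phi_{\mathrm{ang}}|^2)
-\delta K_0\phi^2,
$$
where $K_0>0$ is at our disposal. This form is nondegenerate and has exactly
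one positive direction. Give $X$, $Y$, and $\rho$ the weights $K^2$, $K$,
and $1$. By (\ref{Flux}), with $\tau=1$ for $X$ and $\tau=a$ for $Y$ and
$\rho$, the total form is negative definite on the subspace defined by
(\ref{Hier}) with zero data, provided that $K$ and then $K_0$ are large. This
subspace has codimension ten, so it is maximal. These properties persist for
small $u$. The data are compatible to all orders, since $\ub$ itself solves
the problem for $t\le1/(2R)$.

By the Bianchi identity, $\pa_\mu u^{\mu\nu}$ satisfies a linear homogeneous
system with principal part $P_u$. It vanishes near $t=0$ and on the boundary,
and hence everywhere. The statement on the support follows from (\ref{Weq}),
because the propagation speed is less than $2$.
\end{proof}

We turn to the a priori estimate. Let
$$
Z=(R^{-1}\pa_t,R^{-1}\nabla_x,\Omega),\qquad \tZ=(R^{-1}\pa_t,\Omega),
\qquad |f|_k=\sum_{|\alpha|\le k}|Z^\alpha f|.
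$$
Note that $|\pa f|_k\le CR|f|_{k+1}$. We assume that
\begin{equation}\label{Boot}
\cE[w](t):=\sum_{|\alpha|\le N}\|DZ^\alpha w(t)\|_{L^2(B)}\le\sigma R^{-1}
\quad\mbox{for $t\le T$},
\end{equation}
where $\ve\le\sigma$ and $\sigma$ is a small constant. The constants $C$
below are independent of $\sigma$. We are going to show that
$\cE[w]\le C\ve R^{-1}$.

Integrating $\pa_r(r\phi)$ from the origin, we get
\begin{equation}\label{Sph}
\|\phi(r\,\cdot)\|_{L^2(\Sp)}\le Cr^{-1/2}\|D\phi\|_{L^2(B)}.
\end{equation}
Put $n=[N/2]+1$, so that $n+3\le N$. By (\ref{Boot}), (\ref{Sph}), and the
Sobolev inequalities on $\Sp$ and on $B$,
\begin{equation}\label{Point}
|w|_{n+1}\le C\sigma\min\{1,R^{-1}r^{-1/2}\}.
\end{equation}

Next we rewrite the bounds for $\ub$. Define
$$
p=R(\max\{r,1/4\}-t)+M\log(1+R),\qquad
\Psi=\frac{\ve}{1+t}\log\Bigl(2+\frac{R(1+t)}{\jb{p}}\Bigr).
$$
In the new variables, $q=R(r-t)+M\log(1+Rr)$. We have $p=q$ for $r=1$,
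$|p-q|\le C$ for $r\ge1/4$, and $q\le p<0$ in $\cD\cap\{r\le1/4\}$. Also
$t+r\ge(1+t)/3$ in $\cD$. Therefore (\ref{A1}) and (\ref{A2}) give, in $\cD$,
\begin{equation}\label{Bg}
\begin{gathered}
R|\ub|_{N+1}+\jb{p}|\pa\ub|_N\le C\Psi\le C\ve\log R,\\
|\pa^2\ub|_N+|\pa\ub|_N^2\le CR\Psi\jb{p}^{-3/2},\\
\sum_{|\alpha|\le N}|\tZ^\alpha Q|\le CR^{-1}\Psi\jb{p_+}^{-\gamma}
\quad\mbox{on $r=1$}.
\end{gathered}
\end{equation}

We may assume $\gamma\le3/4$. Put $\vartheta=(2\gamma-1)/4\in(0,1/8]$ and
$t_1=1+R^{-1/4}$. On $[0,t_1]$ we use the weight of type (W1) given by
\begin{equation}\label{Weight}
W=(1+p_+)^{1+2\vartheta},\qquad \lambda=\lambda_0+\tfrac12\vartheta\log R.
\end{equation}
Then $|\pa W|\le CRW$ and $\Psi\le C\ve m$. On $[t_1,\infty)$ we use
$\Theta=1$. There $-p\ge R(t-1)/2\ge R^{3/4}/2$, so that
\begin{equation}\label{Late}
\Psi\jb{p}^{-1}+R\Psi\jb{p}^{-3/2}\le C\ve,\qquad
\Psi\le C\ve\,\varphi(t),
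\end{equation}
where $\varphi(t)=(1+t)^{-1}\log\bigl(2+(t+1)/(t-1)\bigr)$ belongs to
$L^2(1,\infty)$. In both cases (\ref{Point}), (\ref{Bg}), and (\ref{Late})
show that $h=u$ satisfies (\ref{hcond}) in $\cD$ with $\kappa=C\sigma$.

\begin{lemma}\label{Apriori}
Assume $(\ref{Boot})$ with sufficiently small $\sigma$. Let $t_0=0$ and
$T\le t_1$, or let $t_0\ge t_1$, and use the corresponding weight. Put
\begin{align*}
\cN&=\sum_{|\alpha|\le N}\|DZ^\alpha w\|_\circ
+\sum_{|\alpha|\le N}\|D\tZ^\alpha w\|_\pa,\\
\cG&=\Psi\bigl(|\pa w|_N+R\jb{p}^{-3/2}|w|_N\bigr).
\end{align*}
Then
$$
\cN\le C\Bigl(\sum_{|\alpha|\le N}E[Z^\alpha w]
+\sum_{|\alpha|\le N}\|\tZ^\alpha Q\|_\pa+\|\cG\|_*\Bigr).
$$
\end{lemma}

\begin{proof}
Denote the expression in parentheses by $\cR_0$. We claim that
\begin{equation}\label{Src}
|P_uZ^\alpha w|\le C\bigl(\cG+R|w|_n|\pa w|_N+R|\pa w|_n|w|_N\bigr)
\qquad(|\alpha|\le N).
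\end{equation}
Indeed, $[P_u,Z^\alpha]w$ is bounded by a sum of terms
$CR|u|_j|\pa w|_{k+1}$ with $j+k\le N$ and $k\le N-1$, and in each of them
$j\le n$ or $k+1\le n$. By (\ref{Point}) we have
$|F(u)|_j\le C(1+|w|_j)$ and $|F(u)-F(\ub)|_j\le C|w|_j$ for $j\le N$. So the
first and third terms on the right-hand side of (\ref{Weq}) contribute
$C\cG$. For the second term we use Leibniz's rule. If at most $n$ fields fall
on $F(u)$, the result is at most $C(\Psi+R|w|_n)|\pa w|_N$. Otherwise it is
at most $C(1+|w|_N)|\pa w|_n(\Psi+R|w|_n)$, where the last factor is also
bounded by $CR$. This proves (\ref{Src}).

By (\ref{Point}), $R|w|_n\le C\sigma m$. On each sphere, we estimate
$R|w|_N$ in $L^2(\Sp)$ by $C\sigma r^{-1/2}$ using (\ref{Sph}), and
$|\pa w|_n$ in $L^\infty(\Sp)$ by the $L^2(\Sp)$ norm of $|\pa w|_N$. Since
$\Theta$ is radial, we obtain
\begin{equation}\label{Src2}
\sum_{|\alpha|\le N}\|P_uZ^\alpha w\|_*\le C(\|\cG\|_*+\sigma\cN).
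\end{equation}

The Lie derivatives along $\tZ$ preserve (\ref{Con}) and commute with $\cB$.
They differ from the componentwise derivatives by constant matrices. Applying
Theorem~\ref{Lin} to the iterated Lie derivatives of $w$, we get
\begin{equation}\label{Tan}
\sum_{|\alpha|\le N}\tn{\tZ^\alpha w}\le C(\cR_0+\sigma\cN).
\end{equation}

We recover the other derivatives, first for $r\ge1/4$. There the identity
$\pa_r^2=-P_0+\pa_t^2-2r^{-1}\pa_r-r^{-2}\Delta_\omega$ and induction on the
number of radial derivatives give
$$
|\pa w|_N\le C\sum_{|\alpha|\le N}|\pa\tZ^\alpha w|+CR^{-1}|P_0w|_{N-1}.
$$
In the same region, (\ref{Src}), (\ref{Point}), and (\ref{Bg}) imply
$$
R^{-1}|P_0w|_{N-1}\le C\sigma|\pa w|_N
+C\sigma\bigl(1+\jb{p}^{-3/2}\log R\bigr)|w|_N.
$$
Moreover $|w|_N\le C\sum_{|\alpha|\le N}|\tZ^\alpha w|+CR^{-1}|\pa w|_N$.
Absorbing the small multiples of $|\pa w|_N$, we find for $r\ge1/4$ that
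$$
|\pa w|_N+|w|_N\le C\sum_{|\alpha|\le N}
\bigl(|D\tZ^\alpha w|+\jb{p}^{-3/2}(\log R)|\tZ^\alpha w|\bigr).
$$
Since $W\ge1$ and $\int_{1/4}^1W\jb{p}^{-3}dr\le CR^{-1}$, (\ref{Sph}) shows
that at each time
$$
\|\Theta^{1/2}\jb{p}^{-3/2}\phi\|_{L^2(B\setminus B_{1/4})}
\le CR^{-1/2}\|\Theta^{1/2}D\phi\|_{L^2(B)}.
$$
We also have $m\le2\inf_Bm$ for $r\ge1/4$. Hence (\ref{Tan}) yields
\begin{equation}\label{Out}
\sum_{|\alpha|\le N}\|\mathbf 1_{\{r\ge1/4\}}DZ^\alpha w\|_\circ
\le C(\cR_0+\sigma\cN).
\end{equation}

Finally, let $\zeta(r)$ be smooth, with $\zeta=1$ for $r\le1/3$ and $\zeta=0$
for $r\ge1/2$. We apply Lemma~\ref{Scalar} with $\tau=1$ to
$\zeta Z^\alpha w$. There is no boundary term, and the commutator
$[P_u,\zeta]Z^\alpha w$ is controlled by (\ref{Out}). Together with
(\ref{Src2}), (\ref{Tan}), and (\ref{Out}), this gives
$\cN\le C(\cR_0+\sigma\cN)$, and the lemma follows.
\end{proof}

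We apply Lemma~\ref{Apriori} first on $[0,\min\{T,t_1\}]$, with the weight
(\ref{Weight}). If $\phi$ vanishes at $t=0$, then for fixed $x$ the Schwarz
inequality gives
$$
e^{-\lambda t}\phi(t)^2\le\int_0^t\frac{dt'}{W}\int_0^t\Theta\phi_t^2\,dt'
\le\frac{C(1+p_-)}{R}\int_0^t\Theta\phi_t^2\,dt'.
$$
Since $W(1+p_-)\le C\jb{p}^{5/4}$ and $\int R\jb{p}^{-7/4}dt\le C$, it
follows that
$$
\int\Theta R^2\jb{p}^{-3}\phi^2dt\le C\int\Theta\phi_t^2\,dt.
$$
Recalling that $\Psi\le C\ve m$ and that $m$ is independent of $t$, we get
$\|\cG\|_*\le C\ve\cN$. As $1+2\vartheta-2\gamma=-2\vartheta$, (\ref{Bg})
gives
$$
\|\tZ^\alpha Q\|_\pa^2\le\frac{C\ve^2(\log R)^2}{R^2}
\int_0^{t_1}(1+p_+(t,1))^{-2\vartheta}dt
\le C\ve^2R^{-2-2\vartheta}(\log R)^2.
$$
Thus $\cN\le C\ve R^{-1-\vartheta}\log R$. On this interval
$\Theta^{-1/2}\le e^\lambda\le CR^{\vartheta/2}$, so the corresponding
unweighted norm is at most $C\ve R^{-1}$.

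If $T>t_1$, we apply the lemma again on $[t_1,T]$ with $\Theta=1$. We have
just seen that $\cE[w](t_1)\le C\ve R^{-1}$. By (\ref{Bg}) and (\ref{Late}),
\begin{align*}
\|\tZ^\alpha Q\|_\pa&\le C\ve R^{-1}\|\varphi\|_{L^2},\\
\|\cG\|_*&\le C\ve\|\varphi\|_{L^2}\sup_{t_1\le t\le T}\cE[w](t)
+C\ve\,\bigl\||w|_N\bigr\|_*\le C\ve\cN.
\end{align*}
Hence $\cN\le C\ve R^{-1}$ here as well. Altogether,
\begin{equation}\label{Final}
\sup_{t\le T}\cE[w](t)+\sum_{|\alpha|\le N}
\|D\tZ^\alpha w\|_{L^2((0,T)\times\pa B)}\le C_2\ve R^{-1}.
\end{equation}
We fix $\sigma$, and choose $\ve_0\le\sigma$ with $C_2\ve_0\le\sigma/2$. Then
(\ref{Final}) improves (\ref{Boot}). By Lemma~\ref{Local} and continuity, the
solution is global and (\ref{Final}) holds for every $T$. Undoing the scaling
multiplies both norms in (\ref{Final}) by $R^{1/2}$, which gives
(\ref{Err1}) and (\ref{Err2}). The pointwise bound follows from (\ref{Sph})
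and the Sobolev inequality on $\Sp$ for $|x|\ge1$ in the original variables,
and from the Sobolev inequality on the unit ball for $|x|\le1$. This proves
(i).

We next prove (ii). For $t\ge2$, (\ref{Bg}) gives
$\cE[\ub](t)\le C\ve R^{-1}$, and so
$\cE[u](t)\le C\ve R^{-1}\le\sigma R^{-1}$ after decreasing $\ve_0$. Since
$\cB u=0$ there, the proof of Lemma~\ref{Apriori} applies with $(\ub,w)$
replaced by $(0,u)$, and with $Q=0$ and $\Psi=0$. It gives
$$
\sup_{t\ge t_0}\cE[u](t)^2+\int_{t_0}^\infty\cE[u](t)^2dt
\le C\cE[u](t_0)^2\qquad\mbox{for all $t_0\ge2$}.
$$
Consequently $s\,\cE[u](t_0+s)^2\le C^2\cE[u](t_0)^2$ for all $s>0$. Fixing a
large $s$ and iterating, we get $\cE[u](t)\le C\ve R^{-1}e^{-ct}$, which is
(ii).

Finally we prove (iii), in the original variables. Suppose to the contrary
that
\begin{equation}\label{Contra}
\sup_{t\ge0}\|\pa(u_R-\ub)(t)\|_{L^2(B_R)}=o(R^{-1/2})
\quad\mbox{as $R\to\infty$}.
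\end{equation}
By (\ref{A1}), the functions $u^{(s)}(t,x)=s\ub(st,sx)$, $s\ge1$, are bounded
in $L^2_{\rm loc}((0,\infty)\times\R^3)$. Let $u_*$ be a weak limit along a
sequence $s\to\infty$. Then $\pa_\mu u_*^{\mu\nu}=0$, and $|u_*|\le C/t$ for
$r\le t/2$. On compact subsets of $\{r<t\}$, (\ref{Red}) and (\ref{A1}) give
$P_0u^{(s)}=O(s^{-1/2})$, so $P_0u_*=0$ there. On compact subsets of
$\{r>t\ge0\}$, (\ref{A2}) gives $(\pa_t+\pa_r)(ru^{(s)})=O(s^{-\gamma})$.
Integrating along outgoing rays from $t=0$ and using (\ref{A3}), we find
\begin{equation}\label{Ext}
u_*^{00}=-2M/r,\qquad u_*^{0j}=0\qquad\mbox{for $r>t$}.
\end{equation}

We claim that $u_*=0$ for $r<t$. Applying (ii) and (\ref{Contra}) with
$R=s\varrho$, we get
$$
\|\pa u_*\|_{L^2((t',t'+1)\times B_\varrho)}
\le C\varrho^{-1/2}e^{-ct'/\varrho}\qquad(0<\varrho\le t'/2).
$$
Let $\phi$ be a component of $\pa u_*$, mollified in $t$ on a scale $d>0$.
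Since $\Delta^j\phi=\pa_t^{2j}\phi$, it is a smooth solution of $P_0\phi=0$ in
$\{r<t-d\}$. By the last estimate it vanishes to infinite order on $r=0$.
For $H\in\cH_k$, the function $\psi=r\int_{\Sp}H\phi\,d\omega$ satisfies
$\psi_{rr}=\psi_{tt}+k(k+1)r^{-2}\psi$. Given $0<r_1<t'-d$, put
$$
e(r)=\int_{|t-t'|\le r_1-r}(\psi_t^2+\psi_r^2+r^{-2}\psi^2)\,dt
\qquad(0<r<r_1).
$$
Then $e'(r)\le C_ke(r)/r$, while $e(r)=O(r^j)$ for every $j$. Hence $e=0$.
Since $H$, $t'$, $r_1$, and $d$ are arbitrary, $\pa u_*=0$ in $\{r<t\}$. The
claim follows from the decay of $u_*$.

By the claim and (\ref{Ext}), we have
$\pa_\mu u_*^{\mu0}=2Mr^{-1}\delta(r-t)$, where $\delta$ is the Dirac measure.
This contradicts $\pa_\mu u_*^{\mu0}=0$ because $M>0$, and the proof of
Theorem~\ref{Main} is finished.
\qquad\qed

\end{document}
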